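\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\algtext*{EndFor}\algtext*{EndLoop}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tprec}{\mathrm{prec}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O_\epsilon}

\title{Precedence-Constrained Scheduling: An $(e+\eps)$-Approximation\\ in Nearly-Linear Time, and Hardness Beyond 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-preemptive scheduling of precedence-constrained jobs on identical machines to minimize weighted completion time. We give a randomized $(e+\eps)$-approximation algorithm that runs in nearly-linear time. The best previous ratios were $6+\eps$ in nearly-linear time and $2+2\ln2+\eps\approx3.386+\eps$ in polynomial time. For unit-size jobs we improve the best known ratio from $1+\sqrt2$ to $2.303$, again in nearly-linear time. The algorithms combine a list scheduling procedure that runs backward in time with an LP solver that never lists its covering constraints.

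We also show that the ratio $2$, which is achievable for one machine and for makespan, is out of reach: under the Small Set Expansion Hypothesis there is no $2.09$-approximation, even for unit-size jobs. The proof derives the $k$-partite hypothesis of Bazzi and Norouzi-Fard from this assumption.
\end{abstract}

\section{Introduction}

In the problem $P|\tprec|\sum_jw_jC_j$ we are given $m$ identical machines and a set $J$ of $n$ jobs, with sizes $p_j\in\mathbb Z_{\ge0}$ and weights $w_j\in\mathbb Z_{>0}$. There are $\kappa$ acyclic precedence constraints $j\prec j'$, each requiring $j$ to complete before $j'$ starts. The relation $\prec$ need not be transitive. Job $j$ runs without interruption in an interval $(C_j-p_j,C_j]$, at most $m$ jobs may run at any time, and the goal is to minimize $\sum_jw_jC_j$.

Hall, Schulz, Shmoys and Wein \cite{HSSW97} gave a $7$-approximation, and Munier, Queyranne and Schulz \cite{MQS98} a $4$-approximation. Both papers obtain the ratio $3$ for unit-size jobs. Li \cite{Li20} improved the two ratios to $2+2\ln2+\eps$ and $1+\sqrt2$, and to our knowledge these have remained the best in polynomial time. The ratio $2$ is achievable on one machine \cite{HSSW97} and for the makespan objective \cite{Gra69}. In both cases it is optimal under a variant of the Unique Games Conjecture \cite{BK09,Sve11}. No larger lower bound was known for the general problem.

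Li \cite{Li23} later studied which ratios can be achieved in nearly-linear time. That paper matches the polynomial-time ratios for one machine and for unit-size jobs, up to $\eps$. For the general problem it uses a weaker relaxation and obtains $6+\eps$. Except for unit-size jobs, the running time is $\tO((n+\kappa)\log p_{\max})$. Here and below, $\tO(\cdot)$ hides a factor $\poly(\log n,1/\eps)$.

\subsection{Our Results}

Our algorithms are randomized. They always return a feasible schedule, and they achieve the stated ratio with high probability. Running times count arithmetic operations, including $\exp$, $\log$ and floor, and do not depend on the magnitudes of the sizes and weights.

\begin{theorem}\label{thm:general}
For every $\eps>0$, the problem $P|\tprec|\sum_jw_jC_j$ has an $(e+\eps)$-approximation algorithm with running time $\tO(n+\kappa)$.
\end{theorem}

\begin{theorem}\label{thm:unit}
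The problem $P|\tprec,p_j=1|\sum_jw_jC_j$ has a $2.303$-approximation algorithm with running time $\tilde O(n+\kappa)$.
\end{theorem}

Both ratios improve on the best ones known in polynomial time. On one machine, the same method removes the factor $\log p_{\max}$ from the running time of \cite{Li23}.

\begin{theorem}\label{thm:single}
For every $\eps>0$, the problem $1|\tprec|\sum_jw_jC_j$ has a $(2+\eps)$-approximation algorithm with running time $\tO(n+\kappa)$.
\end{theorem}

The natural next goal is a $(2+\eps)$-approximation for any number of machines. We rule this out under the Small Set Expansion Hypothesis (SSEH) of Raghavendra and Steurer \cite{RS10}.

\begin{theorem}\label{thm:hard}
Assuming SSEH, it is NP-hard to approximate $P|\tprec,p_j=1|\sum_jw_jC_j$ within a factor of $2.09$.
\end{theorem}

We do not determine the exact thresholds. Under SSEH they lie in $[2.09,e]$ for general sizes and in $[2.09,2.303]$ for unit sizes.

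On the way to Theorem~\ref{thm:hard} we prove that SSEH implies the $k$-partite hypothesis of Bazzi and Norouzi-Fard \cite{BN15} (Theorem~\ref{thm:layered}). By their reductions, SSEH therefore also excludes a constant-factor approximation for $Q|\tprec|C_{\max}$ and a $(2-\eps)$-approximation for $P|\tprec,\mathrm{pmtn}|C_{\max}$.

\subsection{Our Techniques}

Call a vector of completion times a \emph{timetable} if it respects the sizes and the precedence constraints, but possibly not the number of machines. The algorithms of \cite{MQS98,Li20} place jobs from first to last, and lose a constant factor on long jobs. Such a job either starts early and blocks more urgent work, or starts late and delays its successors. We place the jobs of a timetable from \emph{last to first}. Then each job is delayed by at most $1/m$ times the volume that the timetable processes before the job completes.

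We apply this to the timetable in which every job is placed at the $\theta$-quantile of its LP distribution, for a random $\theta$. Rounding by such ``$\alpha$-points'' is classical \cite{PSW98}. Schulz and Skutella \cite{SS97} used it to obtain the same constant $e$ on one machine with release dates, and Li \cite{Li20} used it for unit-size jobs.

For unit-size jobs we use the greedy algorithm of \cite{HSSW97}, with a stronger relaxation and a new analysis. The idle steps before a job force the jobs that delay it either to have long chains of predecessors or to be early in the LP solution. This gives a differential inequality for the number of busy steps.

Our relaxation has a covering constraint for pairs of comparable jobs, so it is too large to write down. However, the neighborhood of any set in the constraint graph can be found by one longest-path computation. We show that such queries suffice to run a version of Young's parallel algorithm for mixed packing and covering \cite{You01}. The gradients are estimated by sampling, in the spirit of Cohen's estimator for reachability sets \cite{Coh97}. No flow computation is needed.

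The reduction from SSEH follows the framework of Raghavendra, Steurer and Tulsiani \cite{RST12}, as used by Manurangsi \cite{Man18}. The obstacle identified in \cite{BN15} is that errors in a middle layer destroy completeness. We use noise that only erases coordinates, and such noise creates no errors. The remaining errors are then rare enough that all affected vertices can be postponed.

\subsection{Other Related Work}

For one machine with release dates and precedence constraints, the ratio $e$ of \cite{SS97} was improved to $2+\eps$ by Sitters and Yang \cite{SY18}. J\"ager and Warode \cite{JW23} gave a strongly polynomial $3$-approximation for the preemptive version of our problem. The paper \cite{Li23} also treats unrelated machines, which we do not consider. For weighted completion time in that setting, the best polynomial-time ratio we know of is $1.3168+\eps$ \cite{TX26}.

\smallskip\noindent{\bf Organization.} Section~\ref{sec:prelim} defines fractional schedules. Section~\ref{sec:round} rounds them, and Section~\ref{sec:lp} computes them in nearly-linear time. Section~\ref{sec:hard} proves the hardness result.

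\section{Preliminaries}\label{sec:prelim}

We assume that $1/\eps$ is a sufficiently large integer, and rescale $\eps$ at the end to absorb $O(\eps)$ terms. Let $\opt$ be the optimum cost, $(x)_+=\max\{x,0\}$, and $p(K)=\sum_{k\in K}p_k$.

Write $k\preceq j$ if $k=j$ or a precedence chain leads from $k$ to $j$. In that case let $\ell(k,j)$ be the largest total size of such a chain, including both ends. Let $q_j=\max_{k\preceq j}\ell(k,j)$. The \emph{head} of $j$ is $h_j=q_j-p_j$, and $J_s=\{j:h_j\ge s\}$.

A \emph{timetable} is a vector $C\in\mathbb R^J$ with $C_j\ge p_j$ for all $j$, and $C_j\le C_{j'}-p_{j'}$ for all $j\prec j'$. Its starting times $S_j=C_j-p_j$ satisfy $S_j\ge h_j$. The volume of $K\subseteq J$ processed by time $t$ is
\begin{equation}\label{eq:vol}
\vol_C(K,t)=\sum_{k\in K}\min\{p_k,(t-S_k)_+\}=\sum_{k\in K}\int_{t-p_k}^t\mathbf 1[S_k<y]\,dy .
\end{equation}
A \emph{schedule} is a timetable in which each point lies in at most $m$ intervals $(S_j,C_j]$. Rounding all completion times down preserves this property, so we may work with real times.

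\begin{definition}
A \emph{fractional schedule} is a piecewise constant family $(C^\theta)_{\theta\in(0,1]}$ of timetables such that every $C^\theta_j$ is non-decreasing in $\theta$, and
\begin{equation}\label{eq:cap}
\int_0^1\vol_{C^\theta}(J_s,t)\,d\theta\le m(t-s)_+\qquad\text{for all }s,t\ge0 .
\end{equation}
Its \emph{cost} is $\sum_jw_j\bar C_j$, where $\bar C_j=\int_0^1C_j^\theta\,d\theta$.
\end{definition}

The vector $\bar C$ is itself a timetable. We prove the next theorem in Section~\ref{sec:lp}.

\begin{theorem}\label{thm:lp}
Given $B\ge\opt$, in time $\tO(n+\kappa)$ we can find, with high probability, a fractional schedule of cost at most $(1+O(\eps))B$ that consists of $\tO(1)$ timetables.
\end{theorem}

Let $\Phi=\sum_jw_jq_j$. As observed in \cite{Li23}, $\Phi\le\opt\le n\Phi$, because running the jobs on one machine in order of $q_j$ completes $j$ by time $nq_j$. The case $\Phi=0$ is trivial. Otherwise we try the $O(\eps^{-1}\log n)$ values $B=(1+\eps)^i\Phi$, abort any run that exceeds its time bound, and keep the best schedule. So it suffices to compare our schedules with the cost of a fractional schedule.

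\section{Rounding Algorithms}\label{sec:round}

\subsection{Backward List Scheduling}

Algorithm~\ref{alg:back} works on a reversed time axis, on which job $i$ occupies $[y_i,y_i+p_i)$. It keeps the gaps between consecutive completion times of the timetable, and enlarges a gap only while all machines are busy.

\begin{algorithm}[ht]
\caption{Backward list scheduling of a timetable $C$}\label{alg:back}
\begin{algorithmic}[1]
\State number the jobs so that $C_1\ge\dots\ge C_n$ and every job comes before its predecessors
\State $y_1\gets0$
\For{$i\gets2$ to $n$}
\State $y_i\gets$ the least $y\ge y_{i-1}+C_{i-1}-C_i$ lying in fewer than $m$ intervals $[y_k,y_k+p_k)$, $k<i$
\EndFor
\State \Return $\tilde C_i=C_n+y_n-y_i$ for every $i$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:back}
Algorithm~\ref{alg:back} runs in time $O(n\log n+\kappa)$ and returns a schedule in which
\[
\tilde C_j\le C_j+\frac1m\vol_C(J,C_j)\qquad\text{for every job }j.
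\]
\end{lemma}

\begin{proof}
For the running time, keep the $m$ largest right endpoints in a heap. By construction,
\begin{equation}\label{eq:gaps}
y_i-y_k\ge C_k-C_i\ge0\qquad\text{for }k\le i .
\end{equation}
Hence $\tilde C_i\ge C_i\ge p_i$. If $j\prec j'$, then $j'<j$, and so $\tilde C_{j'}-\tilde C_j=y_j-y_{j'}\ge C_{j'}-C_j\ge p_{j'}$.

Consider a point $y$, and let $i$ be the last job whose interval contains it. Every earlier interval containing $y$ also contains $y_i$, so there are fewer than $m$ of these. The intervals $(\tilde C_i-p_i,\tilde C_i]$ are mirror images of the intervals $[y_i,y_i+p_i)$. Thus $\tilde C$ is a schedule.

Let $I_i=[y_{i-1}+C_{i-1}-C_i,\ y_i)$. These intervals are disjoint, and $m$ jobs are running throughout each of them. Telescoping gives $\tilde C_j-C_j=\sum_{i>j}|I_i|$. As $I_i\subseteq[y_j,\infty)$ for $i>j$,
\[
m(\tilde C_j-C_j)\le\sum_k\big|[y_k,y_k+p_k)\cap[y_j,\infty)\big| .
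\]
For $k\ge j$ the summand is $p_k$, and $C_k\le C_j$. For $k<j$ it is $(p_k-(y_j-y_k))_+$, which by \eqref{eq:gaps} is at most $\min\{p_k,(C_j-S_k)_+\}$. In both cases it is at most the contribution of $k$ to $\vol_C(J,C_j)$.
\end{proof}

\subsection{General Job Sizes}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Draw $\theta\in(0,1]$ with density $e-e^\theta$, and apply Algorithm~\ref{alg:back} to $C^\theta$. Fix a job $j$. We use the identity $e-e^\theta=\int_\theta^1e^\sigma d\sigma$, then the monotonicity of $C_j^\theta$, and then \eqref{eq:cap} with $s=0$:
\begin{align*}
\E\big[\vol_{C^\theta}(J,C^\theta_j)\big]
&=\int_0^1e^\sigma\int_0^\sigma\vol_{C^\theta}(J,C_j^\theta)\,d\theta\,d\sigma\\
&\le\int_0^1e^\sigma\int_0^1\vol_{C^\theta}(J,C_j^\sigma)\,d\theta\,d\sigma
\ \le\ m\int_0^1e^\sigma C_j^\sigma\,d\sigma .
\end{align*}
By Lemma~\ref{lem:back},
\[
\E[\tilde C_j]\le\int_0^1(e-e^\theta)C_j^\theta\,d\theta+\int_0^1e^\theta C_j^\theta\,d\theta=e\,\bar C_j .
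\]
There are only $\tO(1)$ distinct timetables, so we can round all of them and keep the best schedule.
\end{proof}

\subsection{One Machine and Unit-Size Jobs}

Both special cases use only $\bar C$, through a shifted form of the parallel inequalities \cite{Que93,HSSW97}.

\begin{lemma}\label{lem:par}
For all $s\ge0$ and $K\subseteq J_s$, we have $\sum_{k\in K}p_k(\bar C_k-p_k/2-s)\ge p(K)^2/(2m)$.
\end{lemma}

\begin{proof}
In any timetable $C$, the jobs of $K$ start at time $s$ or later. Hence
\[
\sum_{k\in K}p_k(C_k-p_k/2-s)=\int_s^\infty\big(p(K)-\vol_C(K,t)\big)\,dt.
\]
Average over $\theta$. By \eqref{eq:cap}, the averaged integrand is at least $(p(K)-m(t-s))_+$, whose integral is $p(K)^2/(2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Run the jobs in non-decreasing order of $\bar C_j$, breaking ties consistently with $\prec$. Let $K$ be the set of jobs up to and including $j$. Lemma~\ref{lem:par} with $s=0$ gives $p(K)^2/2\le p(K)\bar C_j$. So $j$ completes at time $p(K)\le2\bar C_j$.
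\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
A job is \emph{available} if it is unfinished and all its predecessors are complete. In each unit step, run the $m$ available jobs with the smallest values $\bar C_k$, or all of them if there are fewer. With a heap this takes time $O(n\log n+\kappa)$. Fix a job $j$, and suppose it runs in step $T$. We show that $T\le2.3021\,\bar C_j$, which proves the theorem for a small constant $\eps$.

Classify the steps $t=T-1,\dots,1$, in this order. Let $f_t$ be $\bar C_j$ minus the number of slack steps among $t+1,\dots,T-1$. Step $t$ is \emph{tight} if it runs $m$ jobs $k$ with $\bar C_k\le f_t$, and \emph{slack} otherwise. Let $t_1<\dots<t_L$ be the slack steps, and put $t_0=0$. We claim that, for $0\le i\le L$,
\begin{equation}\label{eq:head}
\text{if $k$ runs after step $t_i$ and $\bar C_k\le\bar C_j-L+i$, then $h_k\ge i$.}
\end{equation}
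This is trivial for $i=0$. For $i\ge1$ we have $\bar C_k\le f_{t_i}$, so $k$ is not available in step $t_i$; otherwise that step would be tight. Hence some $k'\prec k$ runs in step $t_i$ or later. Since $\bar C_{k'}\le\bar C_k-1$, induction gives $h_{k'}\ge i-1$, and so $h_k\ge i$.

Taking $k=j$ gives $h_j\ge L$, so $b:=\bar C_j-L-1/2$ is positive. The \emph{level} of a tight step is the number of slack steps before it. A job $k$ in a tight step of level $i$ has $\bar C_k-1/2\le b+i$, and by \eqref{eq:head} it has $h_k\ge i$.

For real $s\in[0,L]$, let $v(s)$ be the number of tight steps of level at least $s$, and let $I(s)=\int_s^Lv$. Then $I(s)$ is the sum, over these steps, of the level minus $s$. Applying Lemma~\ref{lem:par} to the $mv(s)$ jobs in these steps gives
\[
v(s)^2/2\le b\,v(s)+I(s),\qquad\text{and hence}\qquad v(s)\le W(s):=b+\sqrt{b^2+2I(s)} .
\]
We have $W(L)=2b$, and $(W-b)W'=-v$ except at finitely many points. So $(W-b\ln W)'=-v/W\ge-1$. Integrating over $[0,L]$,
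\[
W(0)-2b-b\ln\frac{W(0)}{2b}\le L .
\]
By concavity, $b\ln\frac{W(0)}{2b}\le\frac{W(0)}c+b(\ln\frac c2-1)$ for every $c>0$. Therefore
\[
(1-1/c)\,W(0)\le L+(1+\ln(c/2))\,b.
\]
For $c=4.311$ this yields $W(0)\le1.3021L+2.3021b$. Finally,
\[
T=1+L+v(0)\le1+2.3021(L+b)\le2.3021\,\bar C_j.\qedhere
\]
\end{proof}

\section{Nearly-Linear Time LP Solver}\label{sec:lp}

\subsection{Template Solver for Implicit Covering Constraints}

Let $H=(V,E_H)$ be a graph that we can access only through an oracle. Given $X\subseteq V$, the oracle returns the set $N_H(X)$ of vertices with a neighbor in $X$. Let $P$ be an explicit non-negative matrix with columns indexed by $V$ and at least one row. Consider the system
\begin{equation}\label{eq:mpc}
x\ge0,\qquad Px\le\mathbf1,\qquad x_a+x_b\ge1\quad\forall ab\in E_H .
\end{equation}
Let $N$ be an upper bound on $n$, $1/\eps$, $|V|$, the number of rows of $P$, and every row sum of $P$.

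\begin{theorem}\label{thm:solver}
If \eqref{eq:mpc} is feasible, then with high probability we can find an $x\ge0$ that satisfies all covering constraints, has $Px\le(1+O(\eps))\mathbf1$, and takes $\poly(\log N,1/\eps)$ distinct values. The algorithm has $\poly(\log N,1/\eps)$ rounds. Each uses at most one oracle call, and further time linear in $|V|$ and the number of rows and non-zeros of $P$.
\end{theorem}

We first recall how to count neighbors by sampling.

\begin{lemma}\label{lem:count}
Given $X\subseteq V$, we can use $O(\eps^{-2}\log^2N)$ oracle calls to estimate all the numbers $d_a=|N_H(\{a\})\cap X|$ within a factor $1\pm\eps$. The failure probability is at most $N^{-c}$, for any fixed $c$.
\end{lemma}

\begin{proof}
One call finds the vertices with $d_a=0$, so let $d_a\ge1$. For $i=1,\dots,\lceil\log_2N\rceil+2$, let $X_i$ contain each element of $X$ independently with probability $2^{-i}$. Then $f_i:=\Pr[a\notin N_H(X_i)]=(1-2^{-i})^{d_a}$. By Hoeffding's inequality, $O(\eps^{-2}\log N)$ samples for each $i$ give estimates $\hat f_i$ with additive error at most $\eps/100$, for all $a$ at once.

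We have $f_1\le1/2$ and $f_{i+1}\le f_i^{1/3}$, and the last $f_i$ is at least $3/4$. So the first $i$ with $\hat f_i\ge1/4$ exists and has $f_i\in[1/5,2/3]$. We output $\ln\hat f_i/\ln(1-2^{-i})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
Let $\eta=(\ln N)/\eps$ and $\delta=\eps/\eta$. For the current $x$, put $z_a=e^{-\eta x_a}$ if $x_a<1$, and $z_a=0$ otherwise. Define
\[
A=\sum_ie^{\eta(Px)_i},\qquad Z=\sum_{ab\in E_H}z_az_b,\qquad
\alpha_a=\sum_iP_{ia}e^{\eta(Px)_i},\qquad\beta_a=z_a\sum_{b:\,ab\in E_H}z_b .
\]
Note that $Z=\frac12\sum_a\beta_a$. We run Algorithm~\ref{alg:solver}.

\begin{algorithm}[ht]
\caption{Solver for \eqref{eq:mpc}}\label{alg:solver}
\begin{algorithmic}[1]
\State $x_a\gets\eps/N$ for all $a$; \ $\gamma\gets N^{-2}$; \ $U\gets V$
\Loop
\State compute all $\alpha_a$, and estimates $\hat\beta_a\in[\beta_a/(1+\eps),\beta_a]$\label{st:est}
\State \textbf{if} $\frac12\sum_a\hat\beta_a\le e^{-\eta}/(1+\eps)$ \textbf{then return} $x$
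\State remove from $U$ every $a$ with $\alpha_a\ge(1+\eps)^2\gamma\hat\beta_a$
\State \textbf{if} $U\ne\emptyset$ \textbf{then} $x_a\gets(1+\delta)x_a$ for all $a\in U$ \Comment{an update}
\State \textbf{else} $\gamma\gets(1+\eps)\gamma$; \ $U\gets V$ \Comment{the current phase ends}
\EndLoop
\end{algorithmic}
\end{algorithm}

An updated variable has $\beta_a>0$, and hence $x_a<1$. So each variable is updated $O(\delta^{-1}\log N)$ times, and $x$ and $z$ take $O(\delta^{-1}\log N)$ distinct values. Step~\ref{st:est} can therefore apply Lemma~\ref{lem:count} to each level set of $z$. Assume that all estimates are correct. On return we have $Z\le e^{-\eta}$, so every covering constraint holds.

We first show that $\gamma\le A/Z$ throughout. This is true initially, and updates can only increase $A/Z$. When $a$ is removed from $U$, it has $\alpha_a\ge(1+\eps)\gamma\beta_a$. This remains true until the phase ends, since $\alpha_a$ never decreases and $\beta_a$ never increases. At the end of the phase, a feasible solution $x^*$ of \eqref{eq:mpc} gives
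\[
A\ge\sum_a\alpha_ax^*_a\ge(1+\eps)\gamma\sum_a\beta_ax^*_a\ge(1+\eps)\gamma Z .
\]
So the invariant survives the increase of $\gamma$.

Now consider an update $x\to x+\Delta$ with $Px\le2\cdot\mathbf 1$. Every exponent in $A$ and $Z$ changes by at most $2\eta\delta=2\eps$. The new values $A'$ and $Z'$ thus satisfy
\[
A'-A\le(1+2\eps)\eta\sum_a\alpha_a\Delta_a,\qquad Z-Z'\ge(1-\eps)\eta\sum_a\beta_a\Delta_a .
\]
Each updated variable has $\alpha_a\le(1+\eps)^2\gamma\beta_a\le(1+\eps)^2\beta_aA/Z$. Hence $(A'-A)/A\le c\,(Z-Z')/Z$, where $c=(1+2\eps)(1+\eps)^2/(1-\eps)$. It follows that $AZ^c$ does not increase, so it stays below its initial bound $N^{2+2c}$.

In an iteration that does not return, $Z>e^{-\eta}/(1+\eps)$, and therefore $\ln A\le(1+O(\eps))\eta$. This gives $Px\le(1+O(\eps))\mathbf1$, and justifies the assumption $Px\le2\cdot\mathbf1$ by induction. The last update loses only another factor $1+\delta$.

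Finally, $\gamma\le A/Z\le e^{O(\eta)}$ in such an iteration, so there are $O(\eta/\eps)$ phases. A variable that takes part in the last update of a phase takes part in all its updates. So each phase has $O(\delta^{-1}\log N)$ iterations.
\end{proof}

\subsection{Linear Programming Relaxation}

Let $C^*$ be an optimum schedule, with starting times $S^*$. As in \cite{Li23}, we use the weights to confine each job to a polynomial range of times. Let $D_j=B/\max_{j'\succeq j}w_{j'}$. Then $q_j\le C^*_j\le D_j$, and $k\preceq j$ implies $D_k\le D_j$.

The \emph{grid} is the set of integer powers of $1+\eps$. Let $\lo_j$ be the largest grid point that is at most $\eps D_j/n$, and let $\hi_j$ be the smallest one that is at least $nD_j/\eps$. Let $\Gamma_j$ be the set of grid points in $[\lo_j,\hi_j]$, so that $|\Gamma_j|=\tO(1)$. In this section, $\lceil y\rceil$ is the smallest grid point that is at least $y$, and $\lfloor t\rfloor_j$ is the largest point of $\Gamma_j$ that is at most $t$.

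For $\sigma\in\Gamma_k$, a variable $u_{k\sigma}\ge0$ indicates that $k$ starts before $\sigma$. For $\tau\in\Gamma_j$, a variable $v_{j\tau}\ge0$ indicates that $j$ completes after $\tau$. The constraints are
\begin{align}
u_{k\sigma}+v_{j\tau}&\ge1\qquad\text{if }k\preceq j\text{ and }\sigma+\ell(k,j)>\tau,\label{lp:cover}\\
\sum_jw_j\int_{q_j+\lo_j}^{2\hi_j}v_{j\lfloor t\rfloor_j}\,dt&\le(1+\eps)^2B-\Phi,\label{lp:cost}\\
\sum_{k\in J_s:\ t\in\Gamma_k}\ \int_{\max\{\lo_k,\,t-p_k\}}^tu_{k\lceil y\rceil}\,dy&\le m((1+\eps)t-s).\label{lp:cap}
\end{align}
There is one constraint \eqref{lp:cap} for every $t\in\bigcup_k\Gamma_k$ and $s\in\{0,\eps t,2\eps t,\dots,t\}$.

\begin{lemma}
The constraints \eqref{lp:cover}--\eqref{lp:cap} are feasible.
\end{lemma}

\begin{proof}
The vector $C^\circ_j=C^*_j+\lo_j$ is a timetable of cost at most $(1+\eps)B$. Set $u_{k\sigma}=\mathbf1[S^\circ_k<\sigma]$ and $v_{j\tau}=\mathbf1[C^\circ_j>\tau]$. If $S_k^\circ\ge\sigma$, then $C_j^\circ\ge\sigma+\ell(k,j)$, which gives \eqref{lp:cover}.

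Since $C_j^\circ\le\hi_j$, the equality $v_{j\lfloor t\rfloor_j}=1$ implies $t<(1+\eps)C_j^\circ$. So the integral for $j$ in \eqref{lp:cost} is at most $(1+\eps)C_j^\circ-q_j$, and \eqref{lp:cost} follows.

Next, $u_{k\lceil y\rceil}\le\mathbf1[S_k^*<(1+\eps)y]$. So the integral for $k$ in \eqref{lp:cap} is at most
\[
\min\{p_k,(t-S^*_k/(1+\eps))_+\}\le\vol_{C^*}(\{k\},(1+\eps)t).
\]
The schedule $C^*$ runs the jobs of $J_s$ on $m$ machines after time $s$, which gives \eqref{lp:cap}.
\end{proof}

Divide \eqref{lp:cost} and \eqref{lp:cap} by their right sides, which are at least $\eps B$ and $\eps mt$ respectively. The result has the form \eqref{eq:mpc}, with $\tO(n)$ variables, rows and non-zeros, and with $N=\poly(n/\eps)$.

The oracle takes time $\tO(n+\kappa)$. Given a set of $u$-variables, let $r_k$ be the largest $\sigma$ for which $u_{k\sigma}$ is in the set, or $-\infty$ if there is none. In topological order, compute
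\[
F_j=p_j+\max\{r_j,\max_{k\prec j}F_k\}=\max_{k\preceq j}\,(r_k+\ell(k,j)).
\]
The neighbors of the set are the variables $v_{j\tau}$ with $\tau<F_j$. Sets of $v$-variables are handled symmetrically. So Theorem~\ref{thm:solver} finds, in time $\tO(n+\kappa)$, a solution $(u,v)$ with $\tO(1)$ distinct values. It satisfies \eqref{lp:cover} exactly, and the other constraints up to a factor $1+O(\eps)$.

\subsection{Finishing the Proof of Theorem~\ref{thm:lp}}

For $\theta\in(0,1]$, let $r^\theta_k$ be the largest $\sigma\in\Gamma_k$ with $u_{k\sigma}<\theta$, or $\lo_k$ if there is none. Define
\[
C^\theta_j=\max_{k\preceq j}\,(r_k^\theta+\ell(k,j)).
\]
This is a timetable, and it is non-decreasing in $\theta$. It changes only when $\theta$ passes a value of $u$, so the whole family can be listed in time $\tO(n+\kappa)$. Below, $\theta$ is uniform in $(0,1]$.

\emph{Cost.} We always have $C_j^\theta\le\hi_j+q_j\le2\hi_j$. Suppose that $C_j^\theta>t\ge q_j+\lo_j$. Then the maximizing job $k$ has $\sigma:=r_k^\theta>\lo_k$, and so $u_{k\sigma}<\theta$. By \eqref{lp:cover}, $v_{j\lfloor t\rfloor_j}>1-\theta$. Thus $\Pr[C^\theta_j>t]\le v_{j\lfloor t\rfloor_j}$. Integrating over $t$ and using \eqref{lp:cost},
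\[
\sum_jw_j\bar C_j\le\Phi+\eps B+(1+O(\eps))\big((1+\eps)^2B-\Phi\big)\le(1+O(\eps))B .
\]

\emph{Capacity.} Since $S_k^\theta\ge r_k^\theta$, the probability that $S_k^\theta<y$ is zero for $y\le\lo_k$, and at most $u_{k\lceil y\rceil}$ for $\lo_k<y\le\hi_k$. Let $t$ be a grid point, and let $s\le t$ be a multiple of $\eps t$. Jobs with $\lo_k>t$ have no volume before $t$. A job with $\hi_k<t$ has $p_k\le D_k\le\eps t/n$. The remaining jobs are bounded by \eqref{eq:vol} and \eqref{lp:cap}. Hence
\[
\E[\vol_{C^\theta}(J_s,t)]\le m((1+O(\eps))t-s).
\]
For arbitrary $0\le s\le t$, round $t$ up to the grid and $s$ down to a multiple of $\eps\lceil t\rceil$. This gives a constant $\lambda=1+O(\eps)$ with $\E[\vol_{C^\theta}(J_s,t)]\le m(\lambda t-s)$. For $t<s$ the volume is zero.

We output the family $(\lambda C^\theta)$. Its members are timetables, and \eqref{eq:vol} shows that $\vol_{\lambda C}(K,t)\le\vol_C(K,t/\lambda)$. So it satisfies \eqref{eq:cap}, and its cost is at most $(1+O(\eps))B$.\qed

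\section{Hardness of Approximation}\label{sec:hard}

We identify a regular graph $G$ on a vertex set $U$ with its random walk operator. Inner products and norms refer to the uniform probability measure on $U$.

\begin{hypothesis}[SSEH \cite{RS10}]
For every $\eta>0$ there is a $\mu\in(0,1/2]$ such that it is NP-hard to distinguish the following cases for a regular graph $G$.
\begin{itemize}
\item Yes: some $S$ with $|S|=\mu|U|$ has $\langle\mathbf1_S,G\mathbf1_S\rangle\ge(1-\eta)\mu$.
\item No: every $S$ with $|S|=\mu|U|$ has $\langle\mathbf1_S,G\mathbf1_S\rangle\le\eta\mu$.
\end{itemize}
\end{hypothesis}

The conclusion of the following theorem is the hypothesis proposed in \cite{BN15}, up to the choice of parameters. We prove it in Section~\ref{sec:layered}.

\begin{theorem}\label{thm:layered}
Assume SSEH, and fix integers $k,Q\ge2$ and $\delta\in(0,1)$. Consider graphs with layers $W_1,\dots,W_k$ of equal size $n_0$, in which every edge goes from some $W_\ell$ to $W_{\ell+1}$. It is NP-hard to distinguish the following cases.
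\begin{itemize}
\item Yes: the vertices can be labeled by $1,\dots,Q$ so that labels do not decrease along edges, and each label is used on a $1/Q\pm\delta$ fraction of each layer.
\item No: for every $\ell<k$, any $X\subseteq W_\ell$ and $Y\subseteq W_{\ell+1}$ of size at least $\delta n_0$ are joined by an edge.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:hard}}

Let $L$ be a large multiple of $10$. Apply Theorem~\ref{thm:layered} with $k=L+2$, $Q=L^3$ and $\delta=L^{-6}$. There are $m=L^2n_0$ machines, and the vertices are replaced by unit-size jobs:
\begin{itemize}
\item each vertex of $W_1,\dots,W_L$ by $2L^2+2L$ jobs of weight $1$;
\item each vertex of $W_{L+1}$ by $3L^3$ jobs of weight $1$;
\item each vertex of $W_{L+2}$ by one \emph{heavy} job of weight $n^2$, where $n$ is the total number of jobs.
\end{itemize}
For each edge, all jobs of its first vertex precede all jobs of its second. Up to an additive $1$, the quantity $\opt/(n^2n_0)$ is the least possible average completion time of the heavy jobs.

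\paragraph{No case.}
Fix an integral schedule. Let $t_\ell$ be the first step by the end of which at least $\delta n_0$ vertices of $W_\ell$ have had a job processed. By the No property, fewer than $\delta n_0$ vertices of $W_\ell$ have a job in step $t_{\ell+1}$ or later. So all jobs of at least $(1-2\delta)n_0$ vertices of $W_\ell$ run in steps $t_\ell,\dots,t_{\ell+1}-1$.

For $\ell\le L$ these are more than $2m$ jobs, so $t_{\ell+1}-t_\ell\ge3$. Similarly, $t_{L+2}-t_{L+1}\ge(1-2\delta)3L$. The heavy jobs therefore have average completion time at least $6L-O(1)$.

\paragraph{Yes case.}
We first describe a fluid schedule, in which each layer is a copy of $(0,1]$. The first $L$ layers have volume $2$ each, and layer $L+1$ has volume $3L$, where volume $1$ fills all machines for one step. Half of the fluid crosses the first $L$ layers at once, and the rest follows at a steady rate. Define
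\[
E(\theta)=\begin{cases}0&\theta\le\frac12,\\1.7+5(\theta-\frac12)&\theta>\frac12,\end{cases}
\qquad
r(t)=\begin{cases}1/3&1\le t\le1.7,\\(1-0.4(t-1.7))/3&1.7\le t\le2.7,\\1/5&2.7\le t\le5.2,\end{cases}
\]
with $r=0$ elsewhere. Define $Z(\theta)\in(1,5.2]$ by $\int_1^{Z(\theta)}r=\theta$. Since $\int_1^{2.7}r=1/2$, we have $Z(\theta)\ge E(\theta)+1$, with equality for $\theta>1/2$.

Run the point $\theta$ of layer $\ell\le L$ in step $\lceil LE(\theta)\rceil+\ell$. Run the point $\theta$ of layers $L+1$ and $L+2$ in steps $\lceil LZ(\theta)\rceil+1$ and $\lceil LZ(\theta)\rceil+2$. The step is non-decreasing in $\theta$ and strictly increasing in the layer.

Consider step $i$, and put $t=(i-1)/L$. The first $L$ layers use volume $\lambda(t)=2\,|\{\theta:t-1<E(\theta)\le t\}|$, and layer $L+1$ uses volume $3L\int_{t-1/L}^tr$. We have $\lambda=1$ on $[0,1)$, $\lambda=0$ on $[1,1.7]$, and $\lambda(t)=0.4(t-1.7)$ on $[1.7,2.7]$. Afterwards $\lambda\le0.4$, and $\lambda=0$ beyond $5.2$. Thus $\lambda+3r\le1$. As $3r$ is $0.4$-Lipschitz on $[1,5.2]$, every step has volume at most $1+1/L$.

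Now let $Q'=(1-3/L)Q$. Run all jobs of a vertex with label $i\le Q'$ in the step given to the point $i/Q'$ of its layer. This respects the precedence constraints. An interval of length $x$ receives at most a $(1-3/L)x+O(L^{-3})$ fraction of a layer. So the number of jobs in any step is at most
\[
m\big((1+1/L)^2(1-3/L)+O(L^{-2})\big)\le m .
\]
The vertices with larger labels form an $O(1/L)$ fraction of each layer. We run them afterwards, layer by layer, finishing by time $O(L)$. The average completion time of the heavy jobs is then at most $L\int_0^1Z+O(1)$, and
\[
\int_0^1Z(\theta)\,d\theta=\int_1^{5.2}t\,r(t)\,dt=0.315+0.5755\ldots+1.975<2.866 .
\]
Since $6/2.866>2.093$, the theorem follows for large $L$.\qed

\subsection{Proof of Theorem~\ref{thm:layered}}\label{sec:layered}

For a function $F$ of independent bits, let $\Inf_i(F)=\E\,\mathrm{Var}[F\mid\text{all bits except the $i$-th}]$. We use the following special case of the main theorem of Mossel \cite{Mos10}.

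\begin{theorem}[\cite{Mos10}]\label{thm:mossel}
For all $\alpha,\nu>0$ and $\rho<1$ there are $\gamma_0,\tau>0$ with the following property. Let $(x_i,y_i)$, $1\le i\le R$, be i.i.d.\ pairs of bits, with correlation in $[0,\rho]$ and with all non-zero atom probabilities at least $\alpha$. Let $F,F':\{0,1\}^R\to[0,1]$, where $F(x)$ and $F'(y)$ have means at least $\nu$ and all influences at most $\tau$. Then $\E[F(x)F'(y)]\ge\gamma_0$.
\end{theorem}

\paragraph{Parameters.}
We choose rational constants in the following order.
\begin{enumerate}
\item $K\ge1$ is so large that every binomial distribution of variance at least $K/2$ has all atoms at most $\delta/4$.
\item $\xi=\delta/(12k(K+1))$ and $\beta=\delta^2/128$.
\item $\gamma>0$ is given by Lemma~\ref{lem:mix} below, and $D$ is an integer with $(1-\gamma)^D\le\delta/2$.
\item $\zeta=\delta/(8kD^k(K+1))$.
\item $\eta\le\zeta$ is small enough for Lemma~\ref{lem:mix}.
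\end{enumerate}
SSEH now provides $\mu$ and the graph $G$. Let $R=\lceil K/(\beta\mu)\rceil$ and $\beta_\ell=\beta(1-\xi)^{3(\ell-1)}$. Let $M$ be the walk on $U$ that jumps to a uniform vertex with probability $\zeta$, and otherwise takes a step of $G$.

\paragraph{A coupling of consecutive layers.}
Let $\Omega=(U\cup\{\bot\})^R$. Under the distribution $\mathcal D_\ell$ on $\Omega$, each coordinate is independently a uniform vertex with probability $\beta_\ell$, and $\bot$ otherwise. For $B\in U^R$ and $x\in\{0,1\}^R$, let $B\circ x$ be $B$ with $\bot$ written wherever $x_i=0$. We couple $a\sim\mathcal D_\ell$ and $b\sim\mathcal D_{\ell+1}$ as follows.
\begin{enumerate}
\item Draw $A\in U^R$ uniformly. Obtain $B$ and $B'$ from $A$ independently, by one step of $M$ in each coordinate.
\item Draw $x\in\{0,1\}^R$ with independent bits of mean $\beta_\ell$. Form a chain $x\to x'\to y'\to y$, in which each transition resets every $1$ to $0$ independently with probability $\xi$.
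\item Let $a$ and $b$ be $B\circ x$ and $B'\circ y$, with their coordinates permuted by independent uniform permutations.
\end{enumerate}

\begin{lemma}\label{lem:mix}
There is a $\gamma>0$, depending only on $\delta,\xi,k$, such that the following holds in the No case of SSEH, if $\eta$ is small enough in terms of $\delta,\xi,k,K,\zeta$. For all $\ell<k$ and all $f,g:\Omega\to[0,1]$ with $\E f(a)\ge\delta/2$ and $\E g(b)\ge\delta/2$, we have $\E[f(a)g(b)]\ge\gamma$.
\end{lemma}

\begin{proof}
By averaging over the permutations, we may assume that $f$ and $g$ are symmetric and omit the permutations. Define
\[
f_B(x')=\E[f(B\circ x)\mid B,x'],\qquad g_{B'}(y')=\E[g(B'\circ y)\mid B',y'],
\]
and let $F_A=\E[f_B\mid A]$ and $F'_A=\E[g_{B'}\mid A]$. By conditional independence,
\[
\E[f(a)g(b)]=\E_A\,\E_{x',y'}[F_A(x')F'_A(y')].
\]
A bit of mean $p$ and its image under one transition have squared correlation $\frac{(1-\xi)(1-p)}{1-p(1-\xi)}\le1-\xi$. So Theorem~\ref{thm:mossel} applies to $(x',y')$ with $\nu=\delta/4$, and gives $\gamma_0$ and $\tau\le1$ depending only on $\delta,\xi,k$. We show that $F_A$ violates the condition on its mean with probability at most $1/8$, and the condition on its influences with probability at most $1/8$. The same argument applies to $F'_A$, so the lemma follows with $\gamma=\gamma_0/2$.

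\emph{Means.} Let $\phi$ be a function on $U\cup\{\bot\}$. Then $\E[\phi((B\circ x)_i)\mid A_i]$ equals $\beta_\ell(M\phi)(A_i)$ plus a constant, where $M$ acts on the restriction of $\phi$ to $U$. Its variance is at most $\beta_\ell\,\E[\phi((B\circ x)_i)^2]$. Hence $A_i$ and $(B\circ x)_i$ have maximal correlation at most $\sqrt\beta$. The maximal correlation of a product of independent pairs is the largest one among the pairs \cite{Wit75}. So $\E_{x'}F_A=\E[f(B\circ x)\mid A]$ has variance at most $\beta$. By Chebyshev's inequality, it is below $\delta/4$ with probability at most $16\beta/\delta^2=1/8$.

\emph{Influences.} Conditioning on $x'$ multiplies the Fourier weight of degree $d$ by at most $(1-\xi)^d$. Therefore $\sum_i\Inf_i(f_B)\le\max_dd(1-\xi)^d\le1/\xi$. The set $\Lambda(B)=\{i:\Inf_i(f_B)\ge\tau/2\}$ thus has size at most $c:=2/(\xi\tau)$. Since $f$ is symmetric, permuting $B$ permutes $\Lambda(B)$ accordingly.

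Let $\psi_i(A)=\Pr[i\in\Lambda(B)\mid A]$. Influences are convex and at most $1$, so $\Inf_i(F_A)>\tau$ implies $\psi_i(A)\ge\tau/2$. By symmetry,
\begin{equation}\label{eq:inf}
\Pr[\exists i:\Inf_i(F_A)>\tau]\le\frac{4R}{\tau^2}\,\E[\psi_1^2].
\end{equation}
Fix $A_2,\dots,A_R$, and let $\phi(u)=\Pr[1\in\Lambda(u,B_2,\dots,B_R)]$, so that $\psi_1=(M\phi)(A_1)$. Let $I$ be the set of coordinates $i\ge2$ in which the walk jumped. For uniform $u$ and fixed $I$, the coordinates in $I\cup\{1\}$ are exchangeable. Hence
\[
\E_u\phi(u)\le c\,\E\frac1{|I|+1}\le\frac c{\zeta R}\le\frac{c'\mu}3,\qquad\text{where }c'=3c/\zeta .
\]
Both $\phi/c'$ and $G\phi/c'$ take values in $[0,1]$ and have mean at most $\mu/3$. For large $|U|$, each of them is therefore a convex combination of indicators of sets of size at most $\mu|U|/2$. Any two such sets lie in a common set of size $\mu|U|$. So the No case gives
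\[
\|M\phi\|^2\le\|G\phi\|^2=\langle\phi,G(G\phi)\rangle\le c'^2\eta\mu .
\]
As $R\mu\le2K/\beta$, the right side of \eqref{eq:inf} is at most $8Kc'^2\eta/(\beta\tau^2)$. This is at most $1/8$ for small $\eta$.
\end{proof}

\paragraph{The layered graph.}
We first define layers that carry probability measures. A random vertex of $W_1$ is a single root $a\sim\mathcal D_1$. A random vertex of $W_{\ell+1}$ is a tree with a root $b\sim\mathcal D_{\ell+1}$ and $D$ subtrees, drawn independently given $b$. For each subtree, draw $a$ from the coupling conditioned on $b$, and then draw a vertex of $W_\ell$ conditioned on having root $a$. Each subtree is thus distributed as a random vertex of $W_\ell$. We add an edge to every tree from each of its $D$ subtrees.

The law of $a$ given $b$ is explicit. Every vertex coordinate takes two steps of $M$, every $\bot$ becomes a uniform vertex with probability $(\beta_\ell-\beta_{\ell+1})/(1-\beta_{\ell+1})$, and the coordinates are permuted. Since $R,D,k$ are constants, all vertex probabilities are multiples of $1/n_0$ for some polynomially bounded $n_0$. Copy each vertex, with its edges, in proportion to its probability. This gives layers of size $n_0$, and it suffices to verify the two cases with respect to the measures.

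\paragraph{No case.}
Let $X\subseteq W_\ell$ have measure at least $\delta$, and let $f(a)$ be the probability that a vertex with root $a$ lies in $X$. Let $g$ be the indicator of the roots $b$ with $\E[f(a)\mid b]<\gamma$. Then $\E[f(a)g(b)]<\gamma$, so Lemma~\ref{lem:mix} gives $\E g<\delta/2$. Hence the trees with no subtree in $X$ have measure less than $\delta/2+(1-\gamma)^D\le\delta$.

\paragraph{Yes case.}
Let $S$ be the non-expanding set, and let $s(a)$ be the number of coordinates of $a$ that lie in $S$. Under $\mathcal D_1$ this is binomial, with mean in $[K,K+1]$ and variance at least $K/2$. So we can cut the integers into $Q$ intervals, each containing $s(a)$ with probability $1/Q\pm\delta/4$. Number the intervals from the largest values to the smallest. Passing from $\mathcal D_1$ to $\mathcal D_\ell$ erases a coordinate in $S$ with probability at most $3k\xi(K+1)=\delta/4$. So under every $\mathcal D_\ell$, each interval has probability $1/Q\pm\delta/2$.

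Call a coupled pair $(a,b)$ \emph{bad} if $s(a)<s(b)$. Since $y\le x$, this requires a coordinate with $y_i=1$, $B'_i\in S$ and $B_i\notin S$. Its probability is at most
\[
R\beta\cdot2\mu(\eta+\zeta)\le4(K+1)\zeta .
\]
A tree has at most $kD^k$ child--parent pairs, so it contains a bad pair with probability at most $\delta/2$. Give such trees the label $Q$. Label every other tree by the interval that contains the $s$-value of its root.

Each label then has measure $1/Q\pm\delta$ in each layer. If a tree has no bad pair, then neither do its subtrees, and their roots have $s$-values at least as large as that of its own root. So labels do not decrease along edges.\qed

\end{document}
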